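# A Mean-Field Limit for the Spherically Symmetric Einstein–Vlasov System from Exact Thin Shell Spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the spherically symmetric Einstein–Vlasov system from $N$ self-gravitating thin shells that pass through each other. The $N$-shell spacetimes are exact solutions of general relativity: they are glued from pieces of Schwarzschild spacetime by Israel's junction conditions, with no smoothing or cutoff. We sample the shells independently on an ingoing light cone and prove that the shells and the metric converge on every interval of advanced time on which the Einstein–Vlasov solution is regular. The solution may be large, contain matter at the centre, and form trapped surfaces. The metric converges uniformly at the optimal rate $N^{-1/2}$, up to a logarithm. The proof combines variables in which the impulses at crossings disappear with a weighted uniform comparison of trajectories.

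## 1 Introduction

We consider $N$ concentric spherical shells, in units $G=c=1$. Shell $i$ consists of identical particles of total rest mass $1/N$, which move in all tangential directions with the same specific angular momentum $\ell_i>0$. We write the metric in ingoing Eddington–Finkelstein coordinates,

$$g=-\Big(1-\frac{2m}{r}\Big)b^2\,dv^2+2b\,dv\,dr+r^2d\Omega^2. \tag{1.1}$$

At advanced time $v$, a shell is described by its radius $r_i$ and by $P_i>0$, the derivative of $v$ with respect to the proper time of its particles. Set

$$\mu=\frac1N\sum_{i=1}^N\delta_{(r_i,P_i,\ell_i)},\qquad \kappa=\sqrt{1+\ell^2/r^2}.$$

The shells divide the half-line into $N+1$ cells. On each cell we define

$$\begin{aligned}
y(r)&=1+\int_{r'>r}\frac{P'}{r'}\,d\mu, & b&=\frac1y,\\
B(r)&=\int_{r'<r}\Big(b_+b_-P'+\frac{\kappa'^2}{P'}\Big)d\mu, & m&=\frac{By}{2},\\
\Gamma(r)&=\int_{r'>r}\gamma'\,d\mu, & \gamma&=\frac{\kappa^2+2\ell^2/r^2-b_+b_-P^2}{2r^2P}.
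\end{aligned} \tag{1.2}$$

Primes mark the integration variables. The signs $\pm$ denote the values just outside and just inside the shell in question. We write $\langle X\rangle=(X_++X_-)/2$ and $[X]=X_+-X_-$, and a dot denotes $d/dv$. Each shell moves by

$$\dot r=\frac{\langle b\rangle}{2}-\frac{\langle B\rangle}{2r}-\frac{\langle y\rangle\kappa^2}{2P^2},\qquad
\frac{\dot P}{P}=\langle\Gamma\rangle-\frac{\langle B\rangle}{2r^2}+\frac{\langle y\rangle\ell^2}{r^3P^2}. \tag{1.3}$$

A *solution* is a continuous curve $(r_i,P_i)_{i\le N}$ that satisfies (1.3) except at a locally finite set of times, at each of which exactly two shells cross transversally. Theorem 1.1 shows that these solutions describe exact thin shell spacetimes.

The expected limit is the Einstein–Vlasov system. It consists of a metric $\bar g$ and a density $f\ge0$ on the unit mass shell that is constant along geodesics, coupled by

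$$\bar G_{\alpha\beta}=8\pi\int p_\alpha p_\beta\,f\,d\mathrm{vol}_p .$$

Bars refer to this system throughout. We call a spherically symmetric solution *regular on $[0,T]$* if the following hold.

- The metric has the form (1.1). For $0\le v\le T$ and $r>0$, the functions $\bar b>0$ and $\bar m$ are $C^2$, and $f$ is $C^1$.
- We have $\bar m\to0$ as $r\to0$, and $\bar b=1$ for large $r$.
- The density $f$ is bounded, and $r$, $P$, $1/P$ and $\ell/r$ are bounded on its support.

The last condition holds whenever the centre is smooth and $f$ is continuous with compact support. The particle flux through the cone of constant $v$ is

$$\bar\mu_v=8\pi^2f\,\bar b\,\ell\,dr\,dP\,d\ell .$$

Its total mass is conserved, and by scaling we take it to be one.

### 1.1 Previous results

The Vlasov equation was derived for Lipschitz forces by Braun and Hepp [BH77] and Dobrushin [Dob79]. Singular forces were treated by Hauray and Jabin [HJ15] and, with a cutoff, by Lazarovici and Pickl [LP17]. For the Coulomb and Newton forces without cutoff, the limit is known in one dimension [Tro86, Hau14], in two dimensions [DJ26], and for short times in three dimensions [HL26a, HL26b]. Particle approximations of the Newtonian problem in spherical symmetry go back to Schaeffer [Sch87]. Golse [Gol12] derived a regularized Vlasov–Maxwell system.

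In general relativity, the Einstein–Vlasov system is the standard model of a collisionless gas; see [And11]. Its derivation from an $N$-body problem meets an immediate obstacle. Point masses are not admissible sources in the distributional framework of Geroch and Traschen [GT87], whereas thin shells are.

Shells are governed by Israel's conditions [Isr66]. Counter-rotating matter was studied by Evans [Eva77], crossings in [FK95, IN99, LMW02], and systems of many shells numerically in [GR11].

The closest convergence theorem known to us is due to Rein and Rodewis [RR03], who analyse a particle-in-cell scheme for the spherically symmetric system. Their sources are smeared over an auxiliary length, so the approximations do not solve Einstein's equations. We know of no earlier mean-field limit in which the approximating spacetimes are exact $N$-body solutions.

### 1.2 Main results

We first identify the dynamics (1.3).

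**Theorem 1.1.** *Fix $\ell_1,\dots,\ell_N>0$.*

*(i) For Lebesgue-almost every initial datum, (1.3) has a unique maximal solution on an interval $[0,v^*)$. If $v^*<\infty$, the solution leaves every compact subset of $(0,\infty)^{2N}$.*

*(ii) For every solution, each cell carries a Schwarzschild metric of constant mass $m$, and the innermost cell is flat. Each shell satisfies Israel's junction conditions with surface energy density and pressure*

$$\sigma=\frac{\kappa}{4\pi Nr^2},\qquad \mathfrak p=\frac{\ell^2}{8\pi N\kappa r^4}.$$

*In the coordinates $v$ and $s=\int_0^rb\,dr'$, the metric is continuous and the world lines of the shells are $C^1$, also at crossings.*

The values $\sigma$ and $\mathfrak p$ are those of the particles described above. The last assertion says that crossings are transparent: the shells interact only through gravity.

Our main theorem is the mean-field limit.

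**Theorem 1.2.** *Let $(\bar g,f)$ be regular on $[0,T]$. Let $(r_i,P_i,\ell_i)(0)$, $1\le i\le N$, be independent with law $\bar\mu_0$. Let $(\bar r_i,\bar P_i)$ be the geodesics of $\bar g$ with the same initial data, and set*

$$\eta=\frac{\log N}{N},\qquad \ell_{\min}=\min_i\ell_i .$$

*There is a constant $C$, depending only on $(\bar g,f)$ and $T$, such that the following holds for all large $N$ with probability at least $1-CN^{-1/4}$. The shell solution exists on $[0,T]$, and for all $v\le T$, all $i$ and all $r>0$,*

$$|r_i-\bar r_i|+\bar r_i|P_i-\bar P_i|\le C\,\ell_i^{-1/4}\sqrt\eta, \tag{1.4}$$

$$|b-\bar b|+\frac{|m-\bar m|}{r}\le C\Big(\sqrt\eta+\frac{\eta}{\max\{r,\ell_{\min}\}}\Big). \tag{1.5}$$

Estimate (1.4) gives propagation of chaos: any fixed number of shells converges in probability, uniformly in $v$, to independent geodesics of $\bar g$.

We have $\mathbb P(\ell_{\min}\le\theta N^{-1/2})\le C\theta^2$. Hence (1.5) gives uniform convergence of the metric coefficients, including at the centre, with an error of order $N^{-1/2}\log N$ in probability. The exponent $1/2$ cannot be improved, because at $v=0$ the difference $y-\bar y$ at a fixed radius is an average of independent centred variables.

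No smallness is assumed, and $2\bar m/r$ may exceed one. If $\bar g$ contains a trapped sphere, then (1.5) shows that the shell spacetime contains one too, with probability tending to one. The formation of trapped surfaces in these coordinates is studied in [AR10].

The theorem concerns spherical symmetry and data on a light cone, and it stops before the first singularity of the limit solution. We make no claim about the problem without symmetry.

### 1.3 Outline of the paper

Section 2 states the ingredients of Theorem 1.2, chiefly a deterministic stability theorem, which is proved in Section 3. Section 4 contains the proofs of Theorems 1.1 and 1.2. Section 5 treats the macroscopic system.

We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $N$.

## 2 Outline of the proof of the main results

### 2.1 A common form of the two systems

The geodesic equations contain first derivatives of the metric, and Einstein's equations express these through pointwise values of the energy–momentum tensor. For shells, such terms are Dirac masses. They cancel in the variable $P$.

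Fix $R$ such that $r\le R-1$ on the support of $f$. For a function $G(v,r,P,\ell)$, let $\{G\}(v,r)$ be the density of the $r$-marginal of $G\bar\mu_v$.

**Proposition 2.1.** *For a regular solution, $\bar b$ and $\bar B=2\bar b\bar m$ are given by (1.2) with $\mu$ replaced by $\bar\mu_v$. The geodesics solve (1.3), with all one-sided values equal. Moreover,*

$$\partial_v\log\bar y=\bar\Gamma+\frac{\{\bar bP\dot r\}}{r},\qquad |\{G\}|\lesssim r^2\sup_{\operatorname{supp}f}|G|. \tag{2.1}$$

*The five functions*

$$\mathcal G=\Big(1,\ \ P,\ \ \bar bP,\ \ \bar b^2P+\frac{\kappa^2}{P},\ \ r^2\bar\gamma+2\bar bP\dot r\Big)$$

*are bounded on the support of $f$, and their derivatives along geodesics are $O(1/r)$ there.*

Here $\dot r$ stands for the right-hand side of its equation. We also record that

$$d\bar\mu_v\lesssim \mathbf 1_{\{\ell\le Cr,\ r\le R,\ P\le C\}}\;\ell\,dr\,dP\,d\ell. \tag{2.2}$$

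### 2.2 A stability theorem

Following [LP17], we compare the shells with the geodesics issued from the same data in $\operatorname{supp}\bar\mu_0$. Let $\bar\mu_N$ be the empirical measure of these geodesics. We use three hypotheses, with a constant $C_0$ and for all $v\le T$.

**(H1)** $\ell_{\min}\ge\ell_*:=N^{-5/8}$.

**(H2)** For $G\in\mathcal G$ and $r\le R$,

$$\Big|\int_{r'<r}G\,d(\bar\mu_N-\bar\mu_v)\Big|\le C_0\big(\sqrt\eta\,r^{3/2}+\eta\big).$$

**(H3)** For $\sqrt\eta\le h\le1$ and $\eta^{1/3}\le r\le R$,

$$\frac1N\sum_{\bar r_j\le2r}\Big(\min\Big\{1,\frac{h\ell_j^{-1/4}}{\bar r_j}\Big\}+\mathbf 1_{\{|\bar r_j-r|\le h\ell_j^{-1/4}\}}\Big)\le C_0\big(hr^{3/2}+\eta\big).$$

The exponent in (H1) is chosen so that $\ell_*/\eta^{2/3}\to\infty$ and $N\ell_*^2\to0$.

**Theorem 2.2.** *Assume (H1)–(H3), and assume that the initial datum lies outside the null set of Theorem 1.1(i). Then, for large $N$, we have $v^*>T$, and (1.4) and (1.5) hold with $C$ depending also on $C_0$.*

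The proof is a uniform comparison of trajectories in the manner of Hauray [Hau09, Hau14]. The singular sums are split at a small radius, and the inner part is controlled by counting and a lower bound on distances. The argument is then closed by a continuity argument. Both devices are adapted from [Hau09] and from Höfer and Schubert [HS21, Section 3].

Two further difficulties arise at the centre. The integrand of $\Gamma$ has a derivative of size $r^{-3}$, which would cost a logarithm in Gronwall's inequality. We remove $\Gamma$ by rescaling $P$ with a radial average of $\log y$. Also, a shell may approach the centre much more closely than the size of its own error. We control such passages by an almost monotone angle.

### 2.3 Independent initial data

**Lemma 2.3.** *For independent data with law $\bar\mu_0$, there is a constant $C_0$ such that (H1)–(H3) hold with probability at least $1-CN^{-1/4}$.*

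## 3 Proof of Theorem 2.2

### 3.1 Change of variables

For either system, let $\nu=-d_r\log y$, which is a nonnegative measure in $r$. Define

$$\Pi(r)=\int_{r'<r}r'\,d\nu,\qquad \Lambda(r)=\frac2{r^2}\int_0^rr'\log y\,dr',\qquad U=\Lambda-\log y .$$

Fubini's theorem and $\partial_r\Lambda=-2U/r$ give

$$U(r)=\frac1{r^2}\int_{r'<r}r'\,d\Pi=\frac{\Pi(r)}r-\frac1{r^2}\int_0^r\Pi\,dr',\qquad \Lambda(r)=2\int_r^\infty\frac{U}{r'}\,dr'. \tag{3.1}$$

For the Vlasov solution, $d\bar\Pi=\{\bar bP\}\,dr$. For the shells, $\nu$ has atoms $\nu_j=\log(y_-/y_+)$ at $r_j$, so $\Pi$ has jumps $\hat q_j/N$ with $\hat q_j=Nr_j\nu_j$.

For each shell or geodesic, put $q=Pe^{-\Lambda(v,r)}$. This quantity is continuous at crossings. Set

$$S(r)=\frac1N\sum_{r_j<r}\big(r_j^2\gamma_j+2\hat q_j\dot r_j\big),\qquad \bar S(r)=\int_{r'<r}\big(r'^2\bar\gamma'+2\bar bP'\dot r'\big)\,d\bar\mu_v .$$

We show in (4.2) below that $\dot\nu_j=\gamma_j/N$ between crossings. Since $\Lambda(r)=\sum_j\nu_j\min\{r_j^2/r^2,1\}$, it follows that along a shell

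$$\frac{d}{dv}\Lambda(v,r_i)=\Gamma_-+\frac{S_-}{r_i^2}-\frac{2\dot r_iU_-}{r_i}.$$

The same identity holds along geodesics. Indeed, (2.1) and an integration by parts give $\partial_v\bar\Lambda=\bar\Gamma+\bar S/r^2$.

Let $w=\frac12(q-\kappa^2/q)$ and $E=\frac12(q+\kappa^2/q)$. Then (1.3) becomes

$$\dot r=\frac{\beta w}{q}+\rho,\qquad \frac{\dot q}{q}=\frac{\beta\ell^2}{r^3q^2}+F, \tag{3.2}$$

where

$$\beta=e^{-\Lambda}\langle e^{-U}\rangle,\qquad \rho=e^{-\Lambda}\langle\sinh U\rangle-\frac{\langle B\rangle}{2r},$$

$$F=-\frac{\langle B\rangle}{2r^2}-\frac{S_-}{r^2}+\frac{2\dot rU_-}{r}-\frac{\gamma}{2N}.$$

For geodesics, the last term of $F$ is absent.

To absorb the centrifugal term, we introduce an auxiliary angle by $\dot\varphi=\beta\ell/(r^2q)$ and $\varphi(0)=0$. With the polar frame $e_r,e_\varphi$ of $\mathbb R^2$, let

$$x=re_r,\qquad p=we_r+\frac\ell re_\varphi,\qquad Z=\Big(x+\frac{rp}{E},\ p\Big).$$

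Then $E=\sqrt{1+|p|^2}$, $q=E+p\cdot e_r$ and $\ell/r=p\cdot e_\varphi$. Direct differentiation gives

$$\dot x=\frac{\beta p}{q}+\rho e_r,\qquad \dot p=\frac\rho r\Big(\frac{\ell^2}{r^2q}e_r-\frac\ell re_\varphi\Big)+FEe_r .$$

Using $E+w=q$, we obtain

$$\dot Z=\beta\Big(\frac pE,0\Big)+\frac\rho r\,\Xi_1(r,e_r,p)+F\,\Xi_2(r,e_r,p), \tag{3.3}$$

with smooth functions $\Xi_1,\Xi_2$. On bounded sets, $|p|/E$ stays away from one, so the map $(x,p)\mapsto Z$ is bi-Lipschitz there.

By (2.1), the functions $\bar\Pi,\bar B,\bar S$ are $O(r^3)$, with $r$-derivatives $O(r^2)$. Hence $\bar\Lambda$, $\bar U$, $\bar y$, $\bar U/r$, $\bar B/r^2$ and $\bar S/r^2$ are uniformly Lipschitz in $r$. The last three are $O(r)$. In particular,

$$|\bar\rho_i|/\bar r_i+|\bar F_i|\lesssim\bar r_i. \tag{3.4}$$

### 3.2 The continuity argument

Define

$$\delta(v)=\sqrt\eta+\max_i\sup_{v'\le v}\ell_i^{1/4}\big(|x_i-\bar x_i|+|p_i-\bar p_i|\big)(v').$$

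At $v=0$, hypothesis (H2) with $G=P$ and an integration by parts give $|y-\bar y|\lesssim\sqrt\eta+\eta/r$. Since $y,\bar y\ge1$, the same bound holds for $|\Lambda-\bar\Lambda|$. Initially $r_i=\bar r_i\gtrsim\ell_i\ge\eta^{2/3}$ and $P_i=\bar P_i$. Therefore

$$\delta(0)\lesssim\sqrt\eta,\qquad \sup_ry(0,r)\le\sup\bar y+o(1). \tag{3.5}$$

We work on the largest time interval in $[0,T]\cap[0,v^*)$ on which

$$\delta\le\eta^{1/3}\ell_*^{1/4},\qquad \sup_ry\le\sup\bar y+1. \tag{3.6}$$

By (3.5), both inequalities are strict at $v=0$ for large $N$. Set

$$\delta_j=\delta\ell_j^{-1/4}\le\eta^{1/3},\qquad d_j=\min\{1,\delta_j/\bar r_j\},$$

$$\omega(r)=\delta r^{3/2}+\eta,\qquad \zeta(r)=\delta+\frac\eta r .$$

Under (3.6), the vectors $p_j$ are bounded and $\ell_j\lesssim r_j<R$. The functions $\Lambda$ and $U$ are bounded, and $q_j,P_j,\beta_j$ are bounded above and below by positive constants.

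The unit vectors $e_r$ of shell $j$ and of its geodesic differ by $O(d_j)$, and $\delta_j\lesssim d_j$. Thus

$$|q_j-\bar q_j|+|\ell_j/r_j-\ell_j/\bar r_j|\lesssim d_j. \tag{3.7}$$

Finally, (H2) with $G=1$ gives

$$\mu(r'\le r)\lesssim r^3+\eta,\qquad \frac1N\sum_j\frac1{r_j}\lesssim1+\frac\eta{\ell_*}\lesssim1. \tag{3.8}$$

In particular, $B_\pm/r_j$, $\dot r_j$, $r_j^2\gamma_j$ and $\hat q_j$ are bounded at every shell.

### 3.3 Estimates for the fields

We fix a time at which no crossing occurs.

**Lemma 3.1.** *Let $G\in\mathcal G$, and let $\bar G_j$ be its value on geodesic $j$. Let $G_j$ be uniformly bounded numbers with $|G_j-\bar G_j|\lesssim d_j+a_j$, where $a_j\ge0$. Then, for $r\le R$,*

$$\Big|\frac1N\sum_{r_j<r}G_j-\int_{r'<r}G\,d\bar\mu_v\Big|\lesssim\omega(r)+\frac1N\sum_{r_j<r}a_j .$$

*Proof.* If $r\le\eta^{1/3}$, both terms on the left are $O(\eta)$, by (3.8) and (2.1).

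Otherwise $\delta_j\le r$ for all $j$. Then $r_j<r$ implies $\bar r_j\le2r$. If exactly one of $r_j,\bar r_j$ is smaller than $r$, then $|\bar r_j-r|\le\delta_j$. By (H3) with $h=\delta$,

$$\frac1N\sum_j\big|G_j\mathbf 1_{\{r_j<r\}}-\bar G_j\mathbf 1_{\{\bar r_j<r\}}\big|\lesssim\omega(r)+\frac1N\sum_{r_j<r}a_j .$$

We conclude with (H2) and $\delta\ge\sqrt\eta$. ∎

**Lemma 3.2.** *For $0<r\le R$, and for both one-sided values at the shells,*

$$|B-\bar B|+|S-\bar S|+r|U-\bar U|\lesssim\omega(r),\qquad |\Lambda-\bar\Lambda|+|y-\bar y|\lesssim\zeta(r).$$

*Moreover, $|P_j-\bar P_j|+|\dot r_j-\dot{\bar r}_j|\lesssim d_j+\zeta(r_j)$.*

*Proof.* Let $D(r)=\sup_{r'<r}|\Pi-\bar\Pi|(r')$. By (3.1), $|U_--\bar U|(r)\le2D(r)/r$. Since $P_j/y_-=q_je^{U_-}$ and $Nr_j\to\infty$ uniformly in $j$,

$$\hat q_j=-Nr_j\log\Big(1-\frac{q_je^{U_-}}{Nr_j}\Big)=q_je^{U_-(r_j)}+O\Big(\frac1{Nr_j}\Big).$$

On geodesic $j$ we have $\bar b\bar P_j=\bar q_je^{\bar U(\bar r_j)}$. So Lemma 3.1 applies with $G=\bar bP$ and $a_j=(D(r_j)+1/N)/r_j$. With (3.8), it gives

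$$D(r)\lesssim\omega(r)+\sum_{r_j<r}\frac{D(r_j)}{Nr_j}.$$

The function $\omega$ is increasing and $\sum_j(Nr_j)^{-1}\lesssim1$. The discrete Gronwall inequality therefore yields $D\lesssim\omega$, and hence $|U-\bar U|\lesssim\omega/r$.

The function $r^2(U-\bar U)$ is constant for $r\ge R$. Thus (3.1) gives

$$|\Lambda-\bar\Lambda|(r)\lesssim\omega(R)+\int_r^R\frac{\omega(r')}{r'^2}\,dr'\lesssim\zeta(r).$$

The bounds for $y=e^{\Lambda-U}$ and $P_j=q_je^{\Lambda}$ follow, using (3.7) and the Lipschitz bounds for the Vlasov fields.

By (3.8),

$$\frac1N\sum_{r_j<r}\zeta(r_j)\lesssim\delta(r^3+\eta)+\eta\lesssim\omega(r).$$

Lemma 3.1 with $a_j=\zeta(r_j)$ now gives the bound for $B$. Inserting it in (1.3) gives the bound for $\dot r_j$. The summands of $S$ therefore differ from their Vlasov counterparts by $O(d_j+\zeta(r_j))$, and one more application of Lemma 3.1 gives the bound for $S$. ∎

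Set

$$\varepsilon_i=\delta_i+\frac{\omega(r_i)}{r_i^2}=\delta\ell_i^{-1/4}+\delta r_i^{-1/2}+\frac{\eta}{r_i^2}.$$

Note that $\zeta(r_i)\lesssim\varepsilon_i$ and $\bar r_id_i\le\delta_i$.

We compare each shell field first with the Vlasov field at $r_i$, by Lemma 3.2, and then with its value at $\bar r_i$, by the Lipschitz bounds. The difference $\dot r_i-\dot{\bar r}_i$ enters $F$ multiplied by $\bar U(\bar r_i)/\bar r_i=O(\bar r_i)$. Also $|\gamma_i|/N\lesssim\eta/r_i^2$. We obtain

$$|\beta_i-\bar\beta_i|+\Big|\frac{\rho_i}{r_i}-\frac{\bar\rho_i}{\bar r_i}\Big|+|F_i-\bar F_i|\lesssim\varepsilon_i. \tag{3.9}$$

In (3.3), the differences of $\Xi_1$ and $\Xi_2$ are $O(d_i)$. By (3.4), they are multiplied by $O(\bar r_i)$. Consequently,

$$|\dot Z_i-\dot{\bar Z}_i|\lesssim\varepsilon_i. \tag{3.10}$$

### 3.4 Passages near the centre

**Lemma 3.3.** *As long as (3.6) holds, $\displaystyle\int_0^v\frac{\ell_i}{r_i^2}\,dv'\lesssim1$ for every $i$.*

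*Proof.* We omit the index $i$. By (3.4) and (3.9), $|\rho|/r+|F|\lesssim r+\varepsilon$. Let

$$u=r+\frac\ell r,\qquad \Theta=\arctan\frac wu .$$

The function $\Theta$ is bounded and continuous at crossings. From (3.2),

$$\dot w=\frac{\beta\ell^2}{r^3q}+O(r+\varepsilon),\qquad \dot u=\Big(1-\frac\ell{r^2}\Big)\frac{\beta w}q+O\big(u(r+\varepsilon)\big).$$

Since $w$ is bounded,

$$(u^2+w^2)\dot\Theta=\frac\beta q\Big(\frac{u\ell^2}{r^3}+\frac{\ell w^2}{r^2}-w^2\Big)+O\big(u(r+\varepsilon)\big).$$

We have $u\ell^2/r^3=u^2\ell/r^2-\ell-\ell^2/r^2\ge u^2(\ell/r^2-1)$. Using also $u\ge\max\{r,2\sqrt\ell\}$, we find

$$\dot\Theta\ge c\,\frac\ell{r^2}-C-C\frac{\varepsilon}{\sqrt\ell}.$$

The last term satisfies

$$\frac\varepsilon{\sqrt\ell}=\delta\ell^{-3/4}\Big(1+\Big(\frac\ell{r^2}\Big)^{1/4}\Big)+\eta\ell^{-3/2}\frac\ell{r^2}=o(1)\Big(1+\frac\ell{r^2}\Big),$$

by (3.6) and $\ell_*/\eta^{2/3}\to\infty$. For large $N$ it can be absorbed, and integration proves the lemma. ∎

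### 3.5 Conclusion

The curves $Z_i$ are continuous at crossings, so we may integrate (3.10). By (3.5), Lemma 3.3 and Hölder's inequality,

$$\begin{aligned}
\ell_i^{1/4}|Z_i-\bar Z_i|(v)&\lesssim\sqrt\eta+\int_0^v\delta\Big(1+\Big(\frac{\ell_i}{r_i^2}\Big)^{1/4}\Big)dv'+\eta\ell_i^{-3/4}\\
&\lesssim\sqrt\eta+\Big(\int_0^v\delta^{4/3}dv'\Big)^{3/4}.
\end{aligned}$$

By the bi-Lipschitz property, $\delta(v)$ obeys the same bound. Gronwall's inequality for $\delta^{4/3}$ gives

$$\delta\lesssim\sqrt\eta .$$

This strictly improves the first inequality in (3.6). Lemma 3.2, applied at a radius $c\ell_*$ inside all shells, strictly improves the second. Under (3.6) the solution stays in a compact subset of $(0,\infty)^{2N}$. Theorem 1.1(i) therefore shows that $v^*>T$ and that (3.6) holds on all of $[0,T]$.

Estimate (1.4) follows from $|r_i-\bar r_i|\le\delta_i$, Lemma 3.2 and $\bar r_id_i\le\delta_i$.

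Since $m=By/2$, Lemma 3.2 bounds the left side of (1.5) by $C(\sqrt\eta+\eta/r)$ for $r\le R$. For $r\ge R$, the functions $b,m,\bar b,\bar m$ are constant in $r$, so the bound persists.

Let $r_0=\min\{c\ell_{\min},\sqrt\eta\}$, with $c$ so small that no shell meets $(0,r_0]$. For $r\ge r_0$, the bound just obtained implies (1.5). On $(0,r_0]$ we have $m=0$ and $b$ is constant. There, $\bar m/r$ and the oscillation of $\bar b$ are $O(r_0^2)=O(\eta)$. This proves (1.5) for all $r$. ∎

## 4 Proof of the main results

### 4.1 Proof of Theorem 1.1

**Step 1: the cells are Schwarzschild.** At a shell, (1.2) gives

$$[y]=-\frac P{Nr},\qquad [b]=\frac{b_+b_-P}{Nr},\qquad [B]=r[b]+\frac{\kappa^2}{NP},\qquad [\Gamma]=-\frac\gamma N .$$

The expression for $\dot r$ therefore has no jump:

$$\dot r=\frac{b_\pm}2-\frac{B_\pm}{2r}-\frac{y_\pm\kappa^2}{2P^2}. \tag{4.1}$$

Let $A=\dot P/P-\langle\Gamma\rangle$. From (1.3) and $\langle y\rangle b_+b_-=\langle b\rangle$, we get

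$$A-\frac{\dot r}r=\frac{\langle y\rangle r\gamma}{P}.$$

Hence

$$\frac d{dv}[y]=\langle\Gamma\rangle[y]+\langle y\rangle[\Gamma]=[\Gamma y].$$

The outer cell has $y=1$ and $\Gamma=0$. By induction inwards,

$$\dot y=\Gamma y\ \text{ in every cell},\qquad \frac d{dv}\log\frac{y_-}{y_+}=\frac\gamma N\ \text{ at every shell}. \tag{4.2}$$

Differentiating $N[B]=b_+b_-P+\kappa^2/P$ now gives

$$N\Big(\frac d{dv}[B]+\langle\Gamma\rangle[B]\Big)=\Big(b_+b_-P-\frac{\kappa^2}P\Big)A-\frac{2\ell^2\dot r}{r^3P}=\langle B\rangle\gamma .$$

In the last equality we inserted (1.3); the terms without $\langle B\rangle$ cancel. Thus $\frac d{dv}[B]=-[\Gamma B]$.

The inner cell has $B=0$, so induction outwards gives $\dot B=-\Gamma B$ in every cell. Hence $m=By/2$ is constant. With the time coordinate $\int b\,dv$, the metric of each cell is the Schwarzschild metric in Eddington–Finkelstein form.

When two shells meet, their combined jumps of $y$, $B$ and $\Gamma$ do not depend on their order. This is because the sum of $b_+b_-P/N$ over the two shells equals $r$ times the combined jump of $b$. A crossing therefore changes the fields only in the cell between the two shells.

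**Step 2: junction conditions.** By (4.1), both sides induce the same proper time $d\tau=(\kappa/P)\,dv$ on the shell.

Let $n$ be the outward unit normal, and let $\alpha$ be the normal acceleration of the shell. Put $Q_\pm=b_\pm P/\kappa$, which is the $\tau$-derivative of the Schwarzschild advanced time on either side. The Schwarzschild metric gives

$$n(r)=\frac{dr}{d\tau}+\frac1Q,\qquad \alpha=\frac{d\log Q}{d\tau}+\frac{mQ}{r^2}.$$

Using (4.2), we obtain

$$\frac{[n(r)]}r=-\frac\kappa{Nr^2}=-4\pi\sigma,$$

$$[\alpha]=\frac P\kappa\Big(\frac\gamma N+\frac{[B]}{2r^2}\Big)=\frac{\kappa^2+\ell^2/r^2}{N\kappa r^2}=4\pi(\sigma+2\mathfrak p).$$

These are the angular and temporal components of Israel's conditions [Isr66].

In the coordinates $(v,s)$,

$$g=-W\,dv^2+2\,dv\,ds+r(v,s)^2d\Omega^2,\qquad W=b^2-\frac{bB}r+2\partial_vs .$$

At a shell, $[\partial_vs]=-[b]\dot r$, so (4.1) gives $[W]=0$. Together with (4.2), this yields

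$$W=b(v,0)^2+\int_0^r\Big(\frac B{r'^2}-2\Gamma\Big)b\,dr'.$$

By Step 1, this expression is continuous also at crossing times. So are $r(v,s)$ and the slopes $\dot s_i=\frac12(W-\kappa_i^2/P_i^2)$. This proves (ii).

**Step 3: almost every solution exists.** We adapt Alexander's argument for hard spheres [Ale75]. In this step, constants may depend on $N$.

For each ordering of the radii, the right-hand side of (1.3) is the restriction of a smooth vector field. Let $i,j$ be adjacent shells, and let $y_0$ be the value of $y$ between them. By (4.1),

$$\dot r_i-\dot r_j=-\frac{y_0}2\,\varsigma_{ij}+O(|r_i-r_j|),\qquad \varsigma_{ij}=\frac{\kappa_i^2}{P_i^2}-\frac{\kappa_j^2}{P_j^2}.$$

If $\varsigma_{ij}\ne0$, the two one-sided fields cross the wall $r_i=r_j$ in the same direction. The solution then continues uniquely, both forwards and backwards.

Let $\mathcal J$ be the product of the values of $b$ over all cells. Only $y_0$ changes at the wall, so the flux $\mathcal J(\dot r_i-\dot r_j)$ is continuous there. Crossings therefore preserve the measure $\mathcal J\,dr\,dP$. Between walls, the divergence of the vector field with respect to this measure is locally bounded.

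Fix a compact set $\mathcal K\subset(0,\infty)^{2N}$ and a time $T$. On trajectories that stay in $\mathcal K$ up to time $T$, the flow distorts Lebesgue measure by a bounded factor, however many crossings occur.

Let $h=T/n$, and choose constants $C'\gg C\gg1$. Let $\mathcal N_h\subset\mathcal K$ be the set on which one of the following holds:

- two different pairs satisfy $|r_i-r_j|\le Ch$;
- one pair satisfies $|r_i-r_j|\le Ch$ and $|\varsigma_{ij}|\le C'h$.

Then $|\mathcal N_h|=O(h^2)$. For small $h$, a solution starting in $\mathcal K\setminus\mathcal N_h$ exists for time $h$ and has at most one crossing, which is transversal.

A solution that ceases to exist before time $T$ while staying in $\mathcal K$ must therefore visit $\mathcal N_h$ at one of the times $kh$. The corresponding initial data have measure $O(nh^2)$, which tends to zero as $n\to\infty$. Exhausting $\mathcal K$ and $T$ proves (i). ∎

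### 4.2 Proof of Theorem 1.2

*Proof of Lemma 2.3.* By (2.2), $\bar\mu_0(\ell<t)\lesssim t^2$. So (H1) fails with probability $O(N\ell_*^2)=O(N^{-1/4})$.

For (H2), replace $G$ by $G\mathbf 1_{\{\ell\ge1/N\}}$. This changes the expectations by $O(N^{-2})$, and under (H1) it leaves the empirical sums unchanged. By Proposition 2.1 and $r\gtrsim\ell$, the new functions are $O(N)$-Lipschitz in $v$ along geodesics.

For fixed $(v,r)$, the summands are independent and bounded, with variance $O(r^3)$. Bernstein's inequality gives (H2) with failure probability at most $N^{-10}$, if $C_0$ is large.

Take a union bound over a grid of spacing $N^{-3}$ in $(v,r)$. Between grid points, $G$ changes by $O(N^{-2})$. The indicator can change only for geodesics within distance $O(N^{-3})$ of the grid radius. By Bernstein's inequality again, these form a fraction $O(\eta)$ at every grid point. This proves (H2).

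For (H3), enlarge $2r$ to $3r$ and $h$ to $4h$. It then suffices to treat grid points and dyadic $h$. The summands are independent, nonnegative and bounded by $2$. By (2.2), their expectation is at most a constant times

$$h\int_0^{3r}\frac1{r'}\int_0^{Cr'}\ell^{3/4}\,d\ell\,dr'+h\int_0^{Cr}\ell^{3/4}\,d\ell\lesssim hr^{7/4}\lesssim hr^{3/2}.$$

Bernstein's inequality bounds their average by twice this expectation plus $C\eta$, with failure probability at most $N^{-10}$. A union bound completes the proof. ∎

*Proof of Theorem 1.2.* Conditionally on the $\ell_i$, the initial data have a Lebesgue density. They therefore avoid the null set of Theorem 1.1(i) almost surely. The assertion follows from Lemma 2.3 and Theorem 2.2. ∎

## 5 Reduction and estimates for the macroscopic system

*Proof of Proposition 2.1.* We omit the bars, and put $a=1-2m/r$.

The mass shell relation for (1.1) reads $2b\dot r-ab^2=-\kappa^2/P^2$. This is the first equation in (1.3). It also gives $-p_v=\frac12(ab^2P+\kappa^2/P)$.

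The $rr$ and ${}^v{}_v$ components of Einstein's equations are

$$\frac{\partial_rb}{b}=4\pi rT_{rr},\qquad \partial_rm=-4\pi r^2T^v{}_v .$$

Here $T_{rr}=b\{P\}/(4\pi r^2)$ and $T^v{}_v=\{p_v\}/(4\pi br^2)$. In terms of $y=1/b$ and $B=2bm$, they become

$$\partial_ry=-\frac{\{P\}}r,\qquad \partial_rB=\Big\{b^2P+\frac{\kappa^2}P\Big\}. \tag{5.1}$$

With the boundary conditions, these are the formulas for $y$ and $B$ in (1.2). In particular $b\le1$. This gives (2.2) and the second statement in (2.1), and hence $y$ is bounded.

By Liouville's theorem, $\mu_v$ is transported by the geodesic flow. Differentiating the formula for $y$ gives

$$\partial_vy=Y+\frac{\{P\dot r\}}r,\qquad Y(r)=\int_{r'>r}\frac d{dv}\Big(\frac{P'}{r'}\Big)\,d\mu_v .$$

Define $\Gamma=Y/y$. The first identity in (2.1) follows.

The geodesic equation for $p_r=bP$ is

$$\frac d{dv}(bP)=-\frac P2\,\partial_r(ab^2)+P\dot r\,\partial_rb+\frac{\ell^2}{r^3P}.$$

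Expanding the left side and using (5.1), we obtain

$$\frac{\dot P}P=\Gamma-\frac B{2r^2}+\frac{y\ell^2}{r^3P^2}+\frac1r\Big\{bP\dot r-\frac{b^2P}2+\frac{bPB}{2r}+\frac{\kappa^2}{2P}\Big\}.$$

The expression in braces vanishes by the mass shell relation. This is the second equation in (1.3).

As in Section 4.1, the two equations imply $\dot P/P-\Gamma-\dot r/r=yr\gamma/P$. Therefore

$$\partial_r\Gamma=-b\Big\{\frac Pr\Big(\frac{\dot P}P-\frac{\dot r}r-\Gamma\Big)\Big\}=-\{\gamma\}.$$

Since $\Gamma=0$ for large $r$, this is the formula for $\Gamma$ in (1.2).

It remains to prove the bounds on $\mathcal G$. On the support of $f$ we have $\gamma=O(r^{-2})$, so $\Gamma$ is bounded by (2.1). Since $B=O(r^3)$, equation (1.3) shows that $\dot r$ is bounded and that the derivatives of $P$ and $\ell/r$ are $O(1/r)$.

Both partial derivatives of $y$ are bounded, by (2.1) and (5.1). Differentiating the formula for $B$ then shows that both partial derivatives of $B$ are $O(r^2)$. Each function in $\mathcal G$ is a smooth function of $P$, $\ell/r$, $b$ and $B/r$, with $P$ and $b$ bounded away from zero. The stated bounds follow. ∎
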